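\documentclass{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\M}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\bary}{bar}

\title{Flats in undistorted subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove flat closing, in every dimension, for nonpositively curved groups that are undistorted in a mapping class group. We also show that, without a curvature hypothesis, an undistorted subgroup with no $\Z^2$ need not be hyperbolic.
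\end{abstract}

\maketitle

\section{Introduction}

A {\em $d$--quasiflat} in a finitely generated group is a quasi-isometric embedding of $\Z^d$. The Rank Theorem of Behrstock--Minsky \cite{BM} and Hamenst\"adt \cite{Ham} says that the mapping class group $\Mod(S)$ of a finite type surface has a $d$--quasiflat only if it has a subgroup isomorphic to $\Z^d$. The model for such statements is Gromov's {\em flat closing problem} \cite[6.B$_3$]{Gro} (see also \cite{SW}): if a group acts geometrically on a CAT(0) space containing a $d$--dimensional flat, must it contain $\Z^d$?

Martelli \cite{Mar} recently showed that the general answer is no, already for $d=2$, and it remains to decide for which groups it is yes. This is known for closed real analytic manifolds of nonpositive curvature \cite{BS} and for Coxeter groups \cite{CH}. Azuelos and Hagen \cite{AH} have proved a quasiflat closing theorem for hierarchically hyperbolic groups, which gives flat closing for cube complexes with a factor system. A subgroup of $\Mod(S)$ need not inherit a hierarchical structure, even when it is {\em undistorted}, meaning finitely generated and quasi-isometrically embedded. These results therefore leave the following case of the problem open.

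\begin{question}\label{Q:main}
Does flat closing hold for CAT(0) groups that are undistorted in a mapping class group? Is $\Z^2$ the only obstruction to hyperbolicity for an arbitrary undistorted subgroup?
\end{question}

We have not seen the question stated in this form. Some evidence for the second part comes from the theorem of Bestvina, Bromberg, Kent and Leininger \cite{BBKL} that undistorted purely pseudo-Anosov subgroups are convex cocompact, and hence hyperbolic. We show that the answer to the first part is yes and the answer to the second is no.

The first answer needs only a weak form of curvature. We call a group {\em nonpositively curved} if it acts metrically properly and coboundedly on a complete metric space, preserving a conical bicombing (see \S\ref{S:prelim}). This includes CAT(0) groups. It also includes groups that act in this way on injective metric spaces \cite{Lang}, and so all hierarchically hyperbolic groups \cite{HHP}.

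\begin{maintheorem}
Let $G<\Mod(S)$ be undistorted and nonpositively curved. For every $d\geq 1$ the following are equivalent.
\begin{enumerate}
\item $G$ has a subgroup isomorphic to $\Z^d$.
\item $G$ has a $d$--quasiflat.
\item Some asymptotic cone of $G$ contains a bi-Lipschitz copy of $[0,1]^d$.
\end{enumerate}
\end{maintheorem}

No compatibility is assumed between the bicombing and the geometry of $\Mod(S)$. Taking $G=\Mod(S)$ recovers the Rank Theorem. Every right-angled Artin group is an undistorted subgroup of some mapping class group \cite{CLM}, so the theorem applies to subgroups of these as well.

\begin{corollary}\label{C:flat closing}
Let $G$ act geometrically on a proper {\rm CAT(0)} space $X$. Suppose that a finite index subgroup of $G$ is isomorphic to an undistorted subgroup of a mapping class group or of a right-angled Artin group. If $X$ contains a $d$--dimensional flat, then $G$ contains $\Z^d$. In particular, $G$ is hyperbolic if and only if it does not contain $\Z^2$.
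\end{corollary}
\begin{proof}
A flat in $X$ gives a quasiflat in the finite index subgroup, to which the Main Theorem applies. If $G$ is not hyperbolic, then $X$ contains a flat plane \cite[III.H.1.5]{BH}.
\end{proof}

For example, no finite index subgroup of Martelli's group has an undistorted embedding in any mapping class group or right-angled Artin group.

The second answer comes from a new embedding of a familiar group. The {\em Bestvina--Brady group} of a graph is the kernel of the homomorphism from its right-angled Artin group to $\Z$ that sends every generator to $1$. For a long cycle this kernel is quadratically distorted \cite{Tran}, but adding generators removes the distortion.

\begin{theorem}\label{T:example}
The Bestvina--Brady group of the $16$--cycle is isomorphic to an undistorted subgroup of a right-angled Artin group. Consequently, some mapping class group has an undistorted subgroup that contains no $\Z^2$ and is not hyperbolic.
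\end{theorem}

This group is not finitely presented, and we do not know whether there is a finitely presented example. Nor do we know whether (1) and (2) of the Main Theorem are equivalent for all undistorted subgroups.

\medskip

\noindent{\bf Outline.}
The substance of the Main Theorem is that (2) implies (1). We put a $\Z^d$--invariant probability measure on the space of pairs consisting of a quasiflat in $G$ and a multicurve, with the multicurve as large as possible. A typical quasiflat then returns with positive density to the stabilizer $K<G$ of a multicurve $\sigma$.

Maximality forces each component of $S-\sigma$ to behave in one of two ways. On a {\em fast} component, the quasiflat makes linear progress in the curve graph, and the returns from a cube of side $n$ take only $O(n)$ values there. On a {\em slow} component, the progress is sublinear even in the marking graph. This is Proposition~\ref{P:pieces} (Fast and Slow Pieces), which uses no curvature hypothesis.

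An element of $K$ that is trivial on the fast components moves the quasiflat sublinearly. By Proposition~\ref{P:centralizer} (Sublinear Displacement), its centralizer has a $d$--quasiflat of its own. After passing to centralizers, we may therefore ignore the slow components. There are about $n^d$ returns from a cube of side $n$, and a count shows that $K$ needs $d$ independent commuting elements to make room for them.

Theorem~\ref{T:example} is proved in \S\ref{S:example}, independently of the other sections.

\section{Preliminaries}\label{S:prelim}

Throughout, $S$ is a connected orientable surface of genus $g$ with $p$ punctures, and $\xi(S)=3g-3+p\geq 1$. We write $|\cdot|$ both for a fixed word length on $\Mod(S)$ and for the $\ell^1$ norm on $\Z^d$. Cubes such as $[0,n]^d$ in the domain of a map on $\Z^d$ are understood to consist of integer points.

Curves are essential and nonperipheral, and are taken up to isotopy. A multicurve may be empty. Subsurfaces are connected and essential; annuli are allowed and three-holed spheres are not. We write $Y\subsetneq Z$ when $Y$ is a proper subsurface of $Z$ other than an annulus about a component of $\partial Z$. A curve {\em cuts} $Y$ if it cannot be isotoped off $Y$.

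Each subsurface $Y$ has a curve graph $\CC(Y)$, which is hyperbolic \cite{MM1}, and a marking graph $\M(Y)$; for an annulus we take $\M(Y)=\CC(Y)$. When $Y$ is not an annulus, we treat its boundary components as punctures in defining $\Mod(Y)$, and this group acts properly and cocompactly on $\M(Y)$ \cite{MM2}. If $Y\subsetneq Z$, then some component of $\partial Y$ is a curve in $Z$, and every curve in $Z$ that does not cut $Y$ is within distance $1$ of it in $\CC(Z)$.

Fix a marking $\mu$ of $S$. For $g,h\in\Mod(S)$, let $d_Y(g,h)$ and $d_{\M(Y)}(g,h)$ be the diameters of the union of the projections of $g\mu$ and $h\mu$ to $\CC(Y)$ and to $\M(Y)$. Both satisfy the triangle inequality, and neither changes when $Y$, $g$ and $h$ are translated by the same mapping class. We write $v_Y(g)$ for any vertex in the projection of $g\mu$ to $\CC(Y)$. The next three results are due to Masur and Minsky \cite{MM2}; see \cite[\S2]{BKMM} for the versions inside a subsurface.

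\begin{proposition}[Lipschitz Projection]\label{P:lipschitz}
There is $L$ such that $d_Y(g,h)$ and $d_{\M(Y)}(g,h)$ are at most $L(|g^{-1}h|+1)$ for all $Y$, $g$ and $h$.
\end{proposition}

\begin{proposition}[Bounded Geodesic Image]\label{P:BGI}
There is $M$ with the following property. If $Y\subsetneq Z$ and every vertex of some geodesic from $v_Z(g)$ to $v_Z(h)$ in $\CC(Z)$ cuts $Y$, then $d_Y(g,h)\leq M$.
\end{proposition}

Let $[t]_\beta$ equal $t$ if $t\geq\beta$, and $0$ otherwise.

\begin{theorem}[Distance Formula]\label{T:distance}
There is $\beta_0$ such that for each $\beta\geq\beta_0$ there is $\kappa\geq1$ with
\[ \tfrac1\kappa\, d_{\M(Z)}(g,h)-\kappa\ \leq\ \sum_{Y\subseteq Z}[d_Y(g,h)]_\beta\ \leq\ \kappa\, d_{\M(Z)}(g,h)+\kappa \]
for all subsurfaces $Z$ and all $g,h\in\Mod(S)$.
\end{theorem}

The {\em pieces} of a multicurve $\sigma$ are the components of $S-\sigma$ that are not three-holed spheres. Let $\Mod(S,\sigma)$ consist of the mapping classes that fix each puncture and preserve each curve of $\sigma$ along with each of its sides. For every piece $Y$ there is a restriction homomorphism $p_Y\colon\Mod(S,\sigma)\to\Mod(Y)$. The following can be found in Ivanov's book \cite{Iva}.

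\begin{proposition}[Pure Subgroups]\label{P:pure}
There is a torsion free subgroup $\Gamma<\Mod(S)$ of finite index with the following property. If $K<\Gamma$ preserves a multicurve $\sigma$, then $K<\Mod(S,\sigma)$. For every piece $Y$, the group $p_Y(K)$ is torsion free, and it either preserves a nonempty multicurve in $Y$ or contains a pseudo-Anosov element.
\end{proposition}

The centralizer of a pseudo-Anosov element is virtually cyclic \cite{Iva}. So a torsion free group containing such an element is infinite cyclic or has trivial center.

\begin{proposition}[Abelian Subgroups, \cite{BLM,FLM}]\label{P:abelian}
Abelian subgroups of $\Mod(S)$ are finitely generated, have rank at most $\xi(S)$, and are undistorted. Solvable subgroups are virtually abelian.
\end{proposition}

We record two elementary facts about $\Mod(S,\sigma)$.

\begin{lemma}\label{L:commuting}
Let $\sigma$ be a multicurve and $s\in\Mod(S,\sigma)$.
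\begin{enumerate}
\item[(a)] If $u\in\Mod(S,\sigma)$ and $\langle p_Y(s),p_Y(u)\rangle$ is cyclic for every piece $Y$, then $s$ and $u$ commute.
\item[(b)] Let $\mathcal P$ be the set of pieces with $p_Y(s)\neq1$. There is $C$ such that for all $u\in\Mod(S,\sigma)$,
\[ |u^{-1}su|\leq C+C\sum_{Y\in\mathcal P}d_{\M(Y)}(1,u). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $s$ and $u$ as products of mapping classes supported on the components of $S-\sigma$, each fixing the boundary pointwise. For each component these classes form a central extension of its pure mapping class group, and the latter is trivial for a three-holed sphere. The preimage of a cyclic group in a central extension is abelian, which proves (a).

For $Y\in\mathcal P$, write $p_Y(u)$ as a word of length $O(1+d_{\M(Y)}(1,u))$ in a fixed finite set of Dehn twists in $Y$. Let $v$ be the product of all these words, read in $\Mod(S)$. Then $uv^{-1}$ is trivial on every piece in $\mathcal P$, and so commutes with $s$ by (a). Thus $u^{-1}su=v^{-1}sv$, and (b) follows.
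\end{proof}

A {\em conical bicombing} on a metric space $X$ assigns to each $p,q\in X$ a constant speed geodesic $t\mapsto b(p,q,t)$, $t\in[0,1]$, from $p$ to $q$, so that $b(p,q,t)=b(q,p,1-t)$ and
\[ d\big(b(p,q,t),b(p',q',t)\big)\leq(1-t)\,d(p,p')+t\,d(q,q'). \]
An isometric action is {\em metrically proper} if $\{g\mid d(o,go)\leq R\}$ is finite for all $o$ and $R$. If it is also cobounded, then the group is finitely generated and its orbit maps are quasi-isometries. The next construction is due to Es-Sahib and Heinich \cite{ESH}; see \cite[\S4]{DL} for this setting.

\begin{proposition}[Barycenters]\label{P:barycenters}
Let $X$ be complete with a conical bicombing. For each $k$ there is a symmetric map $\bary\colon X^k\to X$ such that $\bary(p,\dots,p)=p$ and
\[ d\big(\bary(p_1,\dots,p_k),\bary(q_1,\dots,q_k)\big)\leq\frac1k\sum_{i=1}^k d(p_i,q_i). \]
\end{proposition}

Finally, a map $f$ from $\Z^d$ to a group with word length $|\cdot|$ is a {\em quasiflat with constant $\ell$} if
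\[ \tfrac1\ell|x-y|-\ell\ \leq\ |f(x)^{-1}f(y)|\ \leq\ \ell\,|x-y| \qquad\text{for all }x,y\in\Z^d. \]

\section{A criterion for quasiflats in centralizers}

In this section $G$ is any nonpositively curved group, $|\cdot|$ is a word length on $G$, and $X$ is the space on which $G$ acts, with base point $o$.

\begin{proposition}[Sublinear Displacement]\label{P:centralizer}
For every $s\in G$, the centralizer $Z_G(s)$ is nonpositively curved and undistorted in $G$. Suppose further that there is $\ell$ such that, for every $\epsilon>0$, there are arbitrarily large $n$ and quasiflats $f\colon\Z^d\to G$ with constant $\ell$ satisfying
\[ |f(x)^{-1}sf(x)|\leq\epsilon n\qquad\text{for all }x\in[0,n]^d. \]
Then $Z_G(s)$ has a $d$--quasiflat.
\end{proposition}

The reason is that the displacement of $s$ is a convex function, and so grows at least linearly with the distance from the centralizer. The hypothesis therefore puts a cube in an asymptotic cone of the centralizer, and the next lemma turns that cube into a quasiflat. For proper spaces the lemma is due to Kleiner \cite{Kle} and Descombes \cite{Des}. We give their averaging argument in a form that does not need $X$ to be proper.

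\begin{lemma}\label{L:cone}
If an asymptotic cone of $G$ contains a bi-Lipschitz copy of $[0,1]^d$, then $G$ has a $d$--quasiflat.
\end{lemma}
\begin{proof}
Let $\psi$ be a bi-Lipschitz embedding of the cube in a cone of $X$. By Kirchheim's theorem \cite{Kir}, there are an interior point $z$ and a norm $\|\cdot\|$ with $d(\psi(x),\psi(y))=\|x-y\|+o(|x-z|+|y-z|)$. Represent a fine finite net in a small cube at $z$ by sequences in $X$. This gives, for each $\epsilon>0$, arbitrarily large $n$ and maps $g\colon[0,n]^d\to X$ with
\[ \big|\,d(g(x),g(y))-\|x-y\|\,\big|\leq\epsilon n. \]
Take $\epsilon$ small and $n>1/\epsilon$. Put $\rho=\lceil\sqrt\epsilon\,n\rceil$ and $Q=[0,\rho)^d$. For $x\in P=[0,n/2]^d$, let $h(x)$ be the barycenter of the points $g(x+y)$ with $y\in Q$. Then $d(h(x),g(x))=O(\sqrt\epsilon\,n)$.

Fix $v\in\Z^d-\{0\}$. The set $x+Q$ is a disjoint union of at most $|v|\rho^{d-1}$ maximal progressions $y,y+v,\dots,y+(m-1)v$. Translation by $v$ changes such a progression only by replacing $y$ with $y+mv$, and $d(g(y),g(y+mv))\leq m\|v\|+\epsilon n$. By Proposition~\ref{P:barycenters} (Barycenters),
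\[ \Delta_v(x)=\|v\|+|v|\sqrt\epsilon-d(h(x),h(x+v))\ \geq\ 0 \]
whenever $x$ and $x+v$ lie in $P$.

Now sum $\Delta_v$ along a maximal progression in $P$. By the triangle inequality, and since $h$ is close to $g$ at the two ends, the sum is $O_v(\sqrt\epsilon\,n)$. There are $O_v(n^{d-1})$ such progressions, so $\Delta_v(x)>1$ for only $O_v(\sqrt\epsilon\,n^d)$ points $x$.

Given $R$, we may therefore choose $\epsilon$ so small that $P$ contains a translate of $[-R,R]^d$ on which $\big|d(h(x),h(y))-\|x-y\|\big|\leq1$. Compose with a quasi-isometry $X\to G$ and translate so that the center goes to $1$. Balls in $G$ are finite, so as $R\to\infty$ a subsequence converges to a quasiflat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:centralizer}.]
Let $\delta(p)=d(p,sp)$ and $X_r=\{p\mid\delta(p)\leq r\}$. Since $s$ preserves the bicombing,
\begin{equation}\label{E:convex}
\delta(b(q,p,t))\leq(1-t)\,\delta(q)+t\,\delta(p).
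\end{equation}
So $X_r$ is closed, is invariant under $Z_G(s)$, and inherits the bicombing.

As in the CAT(0) case \cite{Rua}, $Z_G(s)$ acts coboundedly on $X_r$. Indeed, every point of $X_r$ is uniformly close to some $go$, and then $d(o,g^{-1}sgo)$ is uniformly bounded. This leaves finitely many possibilities for $g^{-1}sg$, hence for the coset $Z_G(s)g$. Fixing $r=\delta(o)$, so that $X_r$ is nonempty, we obtain the first assertion.

Coboundedness also gives $C$ such that $X_{r+1}$ lies in the $C$--neighborhood of $X_r$. Given $p\in X$, let $D=d(p,X_r)$, choose $q\in X_r$ with $d(p,q)\leq D+1$, and put $t=1/(1+\delta(p))$. By \eqref{E:convex}, the point $b(q,p,t)$ lies in $X_{r+1}$. Hence $D\leq(1-t)(D+1)+C$, which gives
\[ d(p,X_r)\leq(C+1)(1+\delta(p)). \]

For $f$ and $n$ as in the hypothesis, the points $f(x)o$ with $x\in[0,n]^d$ are thus within $O(\epsilon n+1)$ of $X_r$. Rescale by $1/n$ and let $\epsilon\to0$ and $n\to\infty$. The ultralimit is a bi-Lipschitz embedding of $[0,1]^d$ in an asymptotic cone of $X_r$. Now apply Lemma~\ref{L:cone} to $Z_G(s)$.
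\end{proof}

\section{Fast and slow pieces}

We now describe how a quasiflat of $\Mod(S)$ can sit inside a subgroup. Word lengths and quasiflat constants refer to $\Mod(S)$ again, and $\Gamma$ is the subgroup from Proposition~\ref{P:pure} (Pure Subgroups).

\begin{proposition}[Fast and Slow Pieces]\label{P:pieces}
Let $G<\Gamma$ contain the image of a $d$--quasiflat with constant $\ell$. Then there is a multicurve $\sigma$, with stabilizer $K$ in $G$, whose pieces can each be labeled {\em fast} or {\em slow} so that the following hold.
\begin{enumerate}
\item[(i)] For every piece $Y$, the group $p_Y(K)$ contains a pseudo-Anosov element.
\item[(ii)] There are a quasiflat $f\colon\Z^d\to G$ and a set $R\subset\Z^d$ with $f(R)\subset K$ such that $R_n=R\cap[0,n]^d$ satisfies $\liminf\#R_n/n^d>0$, while $\#p_Y(f(R_n))=O(n)$ for every fast piece $Y$.
\item[(iii)] Suppose $s\in K$ and $p_Y(s)=1$ for every fast piece $Y$. For every $\epsilon>0$ and all large $n$, there is a quasiflat $f\colon\Z^d\to G$ with constant $\ell$ such that $|f(x)^{-1}sf(x)|\leq\epsilon n$ for all $x\in[0,n]^d$.
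\end{enumerate}
\end{proposition}

We need two lemmas and the construction of a measure. The first lemma is a version of \cite[Proposition 4.1]{BBKL} for Lipschitz paths and arbitrary subsurfaces. We allow the time intervals to overlap, which shortens the proof.

\begin{lemma}\label{L:intervals}
For each $\ell$ there is $C_1$ with the following property. Let $Z$ be a nonannular subsurface and let $g_0,\dots,g_n\in\Mod(S)$ satisfy $|g_t^{-1}g_{t+1}|\leq\ell$. Then there are $k\leq d_Z(g_0,g_n)$, subsurfaces $W_0,\dots,W_k\subsetneq Z$, and integers $0\leq s_j\leq t_j\leq n$ such that no integer lies in more than $C_1$ of the intervals $[s_j,t_j)$, and
\[ d_{\M(Z)}(g_0,g_n)\leq C_1\Big(1+d_Z(g_0,g_n)+\sum_{j=0}^k d_{\M(W_j)}(g_{s_j},g_{t_j})\Big). \]
\end{lemma}
\begin{proof}
Write $v_t=v_Z(g_t)$ and choose a geodesic $\alpha_0,\dots,\alpha_k$ from $v_0$ to $v_n$ in $\CC(Z)$. Consider the Gromov product $\phi(t)=(v_t|v_n)_{v_0}$. We have $\phi(0)=0$, $\phi(n)=k$, and $|\phi(t+1)-\phi(t)|\leq c$, where $c=L(\ell+1)$. Let $\tau(r)$ be the first $t$ with $\phi(t)\geq r$, or $n$ if there is none. Put
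\[ s_j=\tau(j-c-3)\qquad\text{and}\qquad t_j=\tau(j+3). \]
Since $\tau$ is nondecreasing, the intervals for $j$ and $j'$ are disjoint once $|j-j'|\geq c+6$.

Suppose that $Y\subsetneq Z$ is not cut by $\alpha_j$. Then every curve at distance at least $3$ from $\alpha_j$ cuts $Y$. If $s_j>0$, then $\phi(s_j)<j-3$, so the distance from $\alpha_j$ to any geodesic from $v_0$ to $v_{s_j}$ is at least
\[ (v_0|v_{s_j})_{\alpha_j}=j-(\alpha_j|v_{s_j})_{v_0}\geq j-\phi(s_j)>3. \]
If $t_j<n$, then any geodesic from $v_{t_j}$ to $v_n$ stays at distance at least $\phi(t_j)\geq j+3$ from $v_0$, hence at least $3$ from $\alpha_j$. We may assume $M\geq L$, which covers the cases $s_j=0$ and $t_j=n$. By Proposition~\ref{P:BGI} (Bounded Geodesic Image), both $d_Y(g_0,g_{s_j})$ and $d_Y(g_{t_j},g_n)$ are at most $M$.

Let $\beta=2\beta_0+4M$, and suppose that $Y\subsetneq Z$ has $d_Y(g_0,g_n)\geq\beta$. By the same proposition, some $\alpha_j$ does not cut $Y$. For this $j$,
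\[ d_Y(g_{s_j},g_{t_j})\geq d_Y(g_0,g_n)-2M\geq\tfrac12\,d_Y(g_0,g_n)\geq\beta_0. \]
Moreover, $Y$ lies in one of at most three subsurfaces: the annulus about $\alpha_j$, or a component of $Z-\alpha_j$. Among these, let $W_j$ be one that maximizes $d_{\M(W_j)}(g_{s_j},g_{t_j})$. Theorem~\ref{T:distance} (Distance Formula) with threshold $\beta_0$ gives
\[ \sum_{Y\subsetneq Z}[d_Y(g_0,g_n)]_\beta\leq6\kappa\sum_{j=0}^k\big(d_{\M(W_j)}(g_{s_j},g_{t_j})+1\big). \]
The same theorem for $Z$, with threshold $\beta$, completes the proof.
\end{proof}

We turn to the measure. Invariant measures on spaces of coarse maps from an amenable group were used by Shalom \cite{Sha}, and invariant multicurves for measured groupoids by Kida \cite{Kida}.

Let $\Omega$ be the set of quasiflats $f\colon\Z^d\to G$ with constant $\ell$ and $f(0)=1$. It is nonempty and compact in the topology of pointwise convergence. Let $\Sigma$ be the countable discrete set of multicurves. Then $\Z^d$ acts on $\Omega\times\Sigma$ by the homeomorphisms
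\[ T_x(f,\tau)=\big(f(x)^{-1}f(x+\cdot\,),\ f(x)^{-1}\tau\big). \]
Since $\Z^d$ is amenable, $\Omega\times\{\emptyset\}$ carries an invariant probability measure. Let $q$ be the largest integer such that the pairs whose multicurve has $q$ components carry a nonzero finite invariant measure. Let $\nu$ be an ergodic invariant probability measure on these pairs.

Choose $\sigma$ so that $\Omega_0=\Omega\times\{\sigma\}$ has positive measure, and let $K$ be its stabilizer in $G$. By ergodicity, almost every point has the form $\omega=(f,g\sigma)$ with $g\in G$. For a piece $Y$ of $\sigma$, put $Y(\omega)=gY$. This is well defined by Proposition~\ref{P:pure} (Pure Subgroups), and $Y(T_x\omega)=f(x)^{-1}Y(\omega)$. The functions
\[ a_x(\omega)=d_{Y(\omega)}(1,f(x))\qquad\text{and}\qquad A_x(\omega)=d_{\M(Y(\omega))}(1,f(x)) \]
are subadditive: $a_{x+y}\leq a_x+a_y\circ T_x$, and likewise for $A$.

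Let $e$ be a standard basis vector. By Kingman's theorem \cite{Kin}, the limits
\[ \lambda(Y,e)=\lim_{n\to\infty}\frac{a_{ne}}{n}\qquad\text{and}\qquad\Lambda(Y,e)=\lim_{n\to\infty}\frac{A_{ne}}{n} \]
exist almost everywhere and in $L^1$. Parallel lines in a quasiflat stay a bounded distance apart, so both limits are invariant under all of $\Z^d$, and hence constant. Replacing $e$ by $-e$ does not change them, because $a_{-x}\circ T_x=a_x$ and $A_{-x}\circ T_x=A_x$.

We call $Y$ {\em fast} if $\lambda(Y,e)>0$ for some $e$, and {\em slow} otherwise. The next lemma shows that a slow piece is also slow in its marking graph. Its count of short segments with a large projection is adapted from \cite[Proposition 3.1]{BBKL}. There the count produces a reducible element, and here it produces a larger invariant multicurve.

\begin{lemma}\label{L:slow}
If $\lambda(Y,e)=0$, then $\Lambda(Y,e)=0$.
\end{lemma}
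\begin{proof}
Suppose that $\lambda(Y,e)=0<\Lambda(Y,e)$. For each $n$ and $\omega$, apply Lemma~\ref{L:intervals} with $Z=Y(\omega)$ and $g_t=f(te)$. There are only countably many such inputs, so we may take $k$, $W_j$, $s_j$ and $t_j$ to depend measurably on $\omega$. Our assumptions give
\[ \epsilon_n=\frac1n\int(k+1)\,d\nu\longrightarrow0, \]
and a constant $c>0$ such that, for all large $n$,
\begin{equation}\label{E:linear}
\int\sum_j d_{\M(W_j)}\big(f(s_je),f(t_je)\big)\,d\nu\geq cn.
\end{equation}
Choose integers $r_n\to\infty$ with $r_n\epsilon_n\to0$, and let $B_n=[0,r_n)^d$.

Let $\mathcal D$ be the space of all sets of subsurfaces, which is compact in the product topology. Extend $T_x$ to $\Omega\times\Sigma\times\mathcal D$ by applying $f(x)^{-1}$ to the last coordinate. Write $\langle W\rangle\in\mathcal D$ for the set of all $V\subseteq W$, and define a finite measure
\[ \eta_n=\frac1{n\,\#B_n}\int\ \sum_{x\in B_n}\ \sum_j\ \sum_{s_j\leq t<t_j}\delta_{T_{x+te}(\omega,\langle W_j\rangle)}\ d\nu(\omega), \]
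where $\delta$ denotes a point mass.

Each $t$ lies in at most $C_1$ intervals and $\nu$ is invariant, so the projection of $\eta_n$ to $\Omega\times\Sigma$ is at most $C_1\nu$. The sequence is therefore tight, and a subsequence converges weakly to a finite measure $\eta$. The average over the growing cubes $B_n$ makes $\eta$ invariant. Also, $\eta$ is concentrated on the points $(\omega,\W)$ for which every finite subset of $\W$ lies in a common proper subsurface of $Y(\omega)$, since these points form a closed set on which every $\eta_n$ is concentrated.

\medskip

\noindent{\bf Claim.} The set where $\W\neq\emptyset$ has positive $\eta$--measure.

\begin{proof}[Proof of Claim.]
Let $\kappa$ be the constant of Theorem~\ref{T:distance} (Distance Formula) for $\beta_0$, and fix an integer $m$ with $mc>\kappa^2C_1$. Let $\mathcal F$ be the finite set of subsurfaces $V$ such that $d_V(1,g)\geq\beta_0$ for some $g$ with $|g|\leq\ell m$. The set $U$ of points with $\W\cap\mathcal F\neq\emptyset$ is open and closed, so it suffices to show that $\liminf\eta_n(U)>0$.

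For $x\in B_n$ and $s_j\leq t<t_j$, put
\[ D(x,j,t)=d_{\M(W_j)}\big(f(x+te),f(x+(t+m)e)\big). \]
Travel from $s_je$ to $t_je$ along the parallel line through $x$, in steps of length $m$, and do this once for each residue of $t$ modulo $m$. The triangle inequality and Proposition~\ref{P:lipschitz} (Lipschitz Projection) give
\[ m\,d_{\M(W_j)}\big(f(s_je),f(t_je)\big)\leq\sum_{s_j\leq t<t_j}D(x,j,t)+O(mr_n+m^2). \]
Every term of the sum is at most $L(\ell m+1)$. If a term exceeds $\kappa^2$, then some $V\subseteq W_j$ has projection distance at least $\beta_0$ between the same two elements. In that case $T_{x+te}(\omega,\langle W_j\rangle)\in U$.

Sum over $j$, average over $x$, integrate, and divide by $n$. By \eqref{E:linear},
\[ mc\leq\kappa^2C_1+L(\ell m+1)\,\eta_n(U)+O\big(\epsilon_n(mr_n+m^2)\big). \]
The last term tends to zero, and the claim follows from the choice of $m$.
\end{proof}

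For $\eta$--almost every $(\omega,\W)$ with $\W\neq\emptyset$, consider the possibly disconnected subsurface filled by $\W$. It is already filled by a finite subset of $\W$, so it is not all of $Y(\omega)$. Its boundary components that are curves in $Y(\omega)$ form a nonempty multicurve $\partial\W$. The map $((f,\tau),\W)\mapsto(f,\tau\cup\partial\W)$ is measurable and equivariant. It pushes the restriction of $\eta$ to $\{\W\neq\emptyset\}$ forward to a nonzero finite invariant measure whose multicurves have more than $q$ components. This contradicts the choice of $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:pieces}.]
If $K$ preserved a nonempty multicurve $\tau$ in a piece, then $(f,g\sigma)\mapsto(f,g(\sigma\cup\tau))$ would be well defined and equivariant. The image of $\nu$ would contradict the choice of $q$. So (i) follows from Proposition~\ref{P:pure} (Pure Subgroups).

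\smallskip

For (ii), let $Y$ be fast and choose $e$ with $\lambda=\lambda(Y,e)>0$. Given $\omega$, consider the sequence $\gamma(t)=v_{Y(\omega)}(f(te))$, $t\in\Z$. Its steps are bounded, and almost surely $d(\gamma(0),\gamma(t))/|t|\to\lambda$ as $t\to\pm\infty$. The Gromov products of consecutive terms therefore grow linearly. Summing a geometric series in a visual metric, we see that $\gamma(\pm t)$ converges to a point $\zeta^\pm\in\partial\CC(Y(\omega))$, and that for some $C=C(\omega)$,
\begin{equation}\label{E:converge}
(\gamma(\pm t)|\zeta^\pm)_{\gamma(0)}\geq\lambda t/2-C\qquad\text{for all }t\geq0.
\end{equation}

If $\zeta^+=\zeta^-$, then \eqref{E:converge} gives $d(\gamma(-n),\gamma(n))\leq\lambda n+o(n)$. But this distance is $a_{2ne}(T_{-ne}\omega)$ up to a bounded error, and after division by $n$ it converges to $2\lambda$ in measure. So $\zeta^+\neq\zeta^-$ almost surely, and we may enlarge $C(\omega)$ to ensure that
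\begin{equation}\label{E:between}
(\zeta^-|\zeta^+)_{\gamma(0)}\leq C.
\end{equation}

Fix one value of $C$ so large that the following set $E\subset\Omega_0$ has positive measure. It consists of the points at which \eqref{E:converge} and \eqref{E:between} hold for every fast piece and every choice of the vertices $\gamma(t)$. By the ergodic theorem, there is $\omega=(f,\sigma)\in E$ for which $R=\{x\mid T_x\omega\in E\}$ has positive density in the cubes $[0,n]^d$. For $x\in R$ we have $f(x)^{-1}\sigma=\sigma$, so $f(x)\in K$.

Let $Y$ be fast, and write $\gamma_x(t)=v_Y(f(x+te))$. All these sequences have the same endpoints $\zeta^\pm$, and for $x\in R$ they satisfy \eqref{E:converge} and \eqref{E:between}. By \eqref{E:between}, the points $\gamma_x(0)$ with $x\in R$ lie uniformly close to a fixed quasigeodesic from $\zeta^-$ to $\zeta^+$. Those with $x\in R_n$ are also within $O(n)$ of $\gamma_0(0)$. They can therefore be covered by $O(n)$ sets of diameter at most some constant $r$.

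It remains to bound $d_{\M(Y)}(f(x),f(x'))$ uniformly for $x,x'\in R$ with $d(\gamma_x(0),\gamma_{x'}(0))\leq r$. Indeed, $p_Y(f(x)^{-1}f(x'))$ then lies in a fixed finite set, and (ii) follows.

By \eqref{E:converge} and hyperbolicity, there is $t_0$, independent of $x$ and $x'$, such that
\[ (\gamma_x(t_0)|\gamma_{x'}(t_0))_{\gamma_x(0)}>r+2. \]
Let $V\subsetneq Y$, and let $\alpha$ be a component of $\partial V$ that is a curve in $Y$. If $d(\gamma_x(0),\alpha)>r+1$, then every vertex of a geodesic from $\gamma_x(0)$ to $\gamma_{x'}(0)$ cuts $V$. Otherwise, every vertex of a geodesic from $\gamma_x(t_0)$ to $\gamma_{x'}(t_0)$ does. In both cases, Propositions~\ref{P:lipschitz} (Lipschitz Projection) and~\ref{P:BGI} (Bounded Geodesic Image) give
\[ d_V(f(x),f(x'))\leq M+2L(\ell t_0+1). \]
The distance $d_Y(f(x),f(x'))$ is bounded as well. Theorem~\ref{T:distance} (Distance Formula), with a threshold above these bounds, gives the required bound.

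\smallskip

For (iii), let $Y$ be slow. Lemma~\ref{L:slow} and subadditivity show that $\int A_x\,d\nu=o(n)$, uniformly for $x\in[0,n]^d$. For $\omega=(f,\tau)$, choose $h(\omega)\in G$, depending only on $\tau$, with $h(\omega)\sigma=\tau$. If $\omega\in\Omega_0$, then $u=f(x)h(T_x\omega)$ lies in $K$. Applying Lemma~\ref{L:commuting}(b) to $u$, we find a constant $C'$, depending on $s$, with
\[ |f(x)^{-1}sf(x)|\leq C'\Big(1+|h(T_x\omega)|+\sum_{Y\text{ slow}}d_{\M(Y)}(1,f(x))\Big). \]
The distribution of $|h(T_x\omega)|$ does not depend on $x$. So for every $\epsilon>0$,
\[ \max_{x\in[0,n]^d}\ \nu\big\{\omega\in\Omega_0\ \big|\ |f(x)^{-1}sf(x)|>\epsilon n/2\big\}\longrightarrow0. \]

Choose an $(\epsilon n/4\ell)$--net in $[0,n]^d$ whose cardinality is bounded independently of $n$. Since $\nu(\Omega_0)>0$, for large $n$ some $f$ satisfies $|f(x)^{-1}sf(x)|\leq\epsilon n/2$ at every point of the net. The function $x\mapsto|f(x)^{-1}sf(x)|$ is $2\ell$--Lipschitz, so this proves (iii).
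\end{proof}

\section{Proof of the Main Theorem}

We recall the statement.

\begin{maintheorem}
Let $G<\Mod(S)$ be undistorted and nonpositively curved. For every $d\geq 1$ the following are equivalent.
\begin{enumerate}
\item $G$ has a subgroup isomorphic to $\Z^d$.
\item $G$ has a $d$--quasiflat.
\item Some asymptotic cone of $G$ contains a bi-Lipschitz copy of $[0,1]^d$.
\end{enumerate}
\end{maintheorem}
\begin{proof}
By Proposition~\ref{P:abelian} (Abelian Subgroups), (1) implies (2). Clearly (2) implies (3), and the converse is Lemma~\ref{L:cone}.

Suppose that (2) holds and (1) fails. Passing to a finite index subgroup, we may assume $G<\Gamma$. Among all undistorted, nonpositively curved subgroups of $\Gamma$ that satisfy (2) but not (1), choose $G$ so that its center has the largest possible rank. This is possible because the rank is at most $\xi(S)$. As $G$ is undistorted, its quasiflats are quasiflats of $\Mod(S)$. Let $\sigma$, $K$, $f$ and $R$ be given by Proposition~\ref{P:pieces} (Fast and Slow Pieces).

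Call a piece $Y$ {\em large} if $p_Y(K)$ is not cyclic. By part (i) of that proposition, $p_Y(K)$ then has trivial center. Let $N$ be the subgroup of $K$ that is trivial on all fast pieces.

We first show that $N$ is trivial on all large pieces. Let $s\in N$. Since $G$ is undistorted, the conclusion of part (iii) also holds for a word length on $G$, with a new value of $\ell$. By Proposition~\ref{P:centralizer} (Sublinear Displacement), $Z_G(s)$ is undistorted and nonpositively curved, and has a $d$--quasiflat. It contains no $\Z^d$, and its center contains both $s$ and the center of $G$. By our choice of $G$, some positive power of $s$ is central in $G$. For a large piece $Y$, it follows that $p_Y(s)$ has finite order, and so $p_Y(s)=1$.

Next, let $\mathcal L$ be the set of pieces that are both fast and large, and put
\[ A=\{u\in K\mid p_Y(u)=1\text{ for all }Y\in\mathcal L\}. \]
The group $[A,K]$ is trivial on the pieces in $\mathcal L$, and on every piece that is not large. It therefore lies in $N$, and is trivial on every large piece. So for every large piece $Y$, the group $p_Y(A)$ is central in $p_Y(K)$, and hence trivial. By Lemma~\ref{L:commuting}(a), $A$ is central in $K$. In particular it is free abelian, say of rank $a$.

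Choose a minimal subset $\{Y_1,\dots,Y_r\}\subseteq\mathcal L$, possibly empty, such that $A$ is exactly the subgroup of $K$ that is trivial on $Y_1,\dots,Y_r$. By minimality, there are $u_i\in K$ with $p_{Y_i}(u_i)\neq1$ and $p_{Y_j}(u_i)=1$ for $j\neq i$. The commutator $[u_i,u_j]$ lies in $A$, so $\langle u_i,u_j\rangle$ is nilpotent. By Proposition~\ref{P:abelian} (Abelian Subgroups) it is virtually abelian, and so $[u_i,u_j]^{m^2}=[u_i^m,u_j^m]=1$ for some $m\geq1$. Since $\Gamma$ is torsion free, $u_i$ and $u_j$ commute. Each $p_{Y_i}(u_i)$ has infinite order, and therefore
\[ \langle A,u_1,\dots,u_r\rangle\cong\Z^{a+r}. \]

Finally we count the set $f(R_n)\subset K$. By part (ii), it meets $O(n^r)$ cosets of $A$. Its diameter is $O(n)$ and $A$ is undistorted, so it has $O(n^a)$ elements in each coset. The fibers of $f$ have bounded cardinality, and hence
\[ \#R_n=O(n^{a+r}). \]
Since $R$ has positive density, $a+r\geq d$. Thus $G$ contains $\Z^d$, contrary to our assumption.
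\end{proof}

\section{An undistorted Bestvina--Brady group}\label{S:example}

Let $A_0$ be the right-angled Artin group of the $16$--cycle, with generators $c_i$ for $i\in\Z/16$. Its Bestvina--Brady group $H_0$ is generated by the elements $c_{i-1}^{-1}c_i$ \cite{DiL}. It is not finitely presented \cite{BB}, and so it is not hyperbolic.

Nor does $H_0$ contain $\Z^2$. By Servatius's Centralizer Theorem \cite{Ser}, any $\Z^2$ in $A_0$ is conjugate into a subgroup $\langle c_i\rangle\times\langle c_{i-1},c_{i+1}\rangle$. The intersection of the normal subgroup $H_0$ with this product projects injectively to the free factor. In view of \cite{CLM}, Theorem~\ref{T:example} reduces to finding an undistorted copy of $H_0$ in a right-angled Artin group.

Form a right-angled Artin group $A_1$ by adding pairwise commuting generators $y_1,\dots,y_8$, where $y_i$ commutes with $c_j$ exactly when $j\equiv i-1$ or $j\equiv i$ modulo $8$. For $1\leq i\leq8$ put $z_i=y_i$ and $z_{i+8}=y_i^{-1}$. Let $H<A_1$ be generated by
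\[ e_i=c_{i-1}^{-1}z_ic_i,\qquad i\in\Z/16, \]
and let $\pi\colon A_1\to A_0$ be the retraction that kills the $y_i$. Then $\pi(H)=H_0$.

\begin{proposition}[Undistorted Embedding]\label{P:example}
The map $\pi\colon H\to H_0$ is an isomorphism, and $|g|_H\leq5\,|g|_{A_1}$ for all $g\in H$.
\end{proposition}

The distortion of $H_0$ in $A_0$ comes from long words in which most of the letters $c_i$ cancel. We will see that in such words enough of the letters $y_i$ survive.

The three factors of $e_i$ commute, so a telescoping product gives
\begin{equation}\label{E:relation}
e_i^ne_{i+1}^n\cdots e_{i+15}^n=1\qquad\text{for all }i\text{ and }n.
\end{equation}
These are the relations of the Dicks--Leary presentation of $H_0$ \cite{DiL}.

Let $w=e_{i_1}^{n_1}\cdots e_{i_r}^{n_r}$ be a geodesic word in $H$, with $n_p\neq0$ and $i_p\neq i_{p+1}$. We refer to a syllable by its position $p$, and call $i_p$ its {\em index}. A {\em plateau} is a string of consecutive syllables with equal exponents whose indices increase by one at every step, or decrease by one at every step. By \eqref{E:relation}, a plateau of nine syllables equals a product of seven with exponents of the same size. So $w$ has no plateau of nine syllables.

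A {\em $j$--block} is a maximal nonempty string of consecutive syllables with indices in $\{j,j+1\}$. Its {\em weight} $a(B)$ is the total exponent of $c_j$ in it, that is, the exponent sum of $e_j$ minus that of $e_{j+1}$. A syllable of index $i$ lies in one $(i-1)$--block and one $i$--block. We call it {\em straight} if it has two neighbors, whose indices are $i-1$ and $i+1$ in some order. If $p$ is not straight, then one of its blocks is $\{p\}$, with weight $\pm n_p$.

\begin{lemma}\label{L:blocks}
The element $\pi(w)$ has a reduced expression in $A_0$ with one factor $c_j^{a(B)}$ for each $j$ and each $j$--block $B$ of nonzero weight. In particular, $|\pi(w)|_{A_0}=\sum_B|a(B)|$.
\end{lemma}
\begin{proof}
The letter $c_j$ commutes with every letter in the image of a $j$--block, so we may collect its occurrences in each $j$--block into one power. The resulting word is reduced provided that any two $j$--blocks are separated by an $l$--block of nonzero weight with $l\notin\{j-1,j,j+1\}$.

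Suppose this fails for two blocks $B$ and $B'$, where we may take $j=0$. The syllable just after the first of them has index in $\{2,\dots,15\}$. An $l$--block with $2\leq l\leq14$ that contains a syllable between $B$ and $B'$ lies entirely between them. It has weight zero, and so it has more than one syllable.

It follows that between $B$ and $B'$, every syllable with index in $\{3,\dots,14\}$ is straight, every syllable of index $2$ has a neighbor of index $3$, and every syllable of index $15$ has a neighbor of index $14$. Following neighbors, we find consecutive syllables with indices $2,3,\dots,15$, in this order or its reverse. For $3\leq l\leq13$, the $l$--block in this string has exactly two syllables and weight zero. The twelve syllables with indices $3,\dots,14$ therefore form a plateau, which is impossible.
\end{proof}

Spell each syllable as $c_{i-1}^{-n}z_i^nc_i^n$, so that $w$ becomes an edge path in the universal cover of the Salvetti complex of $A_1$. Call a syllable $p$ {\em free} if each of the $|n_p|$ hyperplanes dual to the edges of its middle factor is crossed only once by this path.

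\begin{lemma}\label{L:plateau}
Suppose that $p$ is straight and not free. For some $\varepsilon\in\{1,-1\}$, the syllables $p+\varepsilon,\dots,p+6\varepsilon$ form a plateau, and $\{p,p+\varepsilon\}$ is a block. Moreover, $p+3\varepsilon$ is free.
\end{lemma}
\begin{proof}
Let $i=i_p$. Some hyperplane dual to a $z_i$--edge of $p$ is crossed again in a different syllable $p'$, whose index is $i$ or $i+8$. Inverting $w$ if necessary, we assume $p'>p$ and take $\varepsilon=1$.

Let $u$ be the subword from $p$ to $p'$ inclusive. It represents an element of the subgroup generated by $z_i$ and the generators that commute with $z_i$. So $\pi(u)\in\langle c_{i-1},c_i,c_{i+7},c_{i+8}\rangle$. By Lemma~\ref{L:blocks}, applied to the geodesic word $u$, every $l$--block of $u$ with $l\notin\{i-1,i,i+7,i+8\}$ has weight zero.

Since $p$ is straight, $p+1$ has index $i\pm1$. The two cases are symmetric, so suppose it is $i+1$. For $t=1,\dots,6$ in turn, the $(i+t)$--block of $u$ containing $p+t$ has more than one syllable, and this forces $p+t+1$ to have index $i+t+1$. Hence $\{p+t,p+t+1\}$ is a block of $w$ for $0\leq t\leq5$, and its weight is zero for $1\leq t\leq5$. This proves the first assertion.

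The syllable $p+3$ is straight. If it were not free, the first assertion would make either $p+4,\dots,p+9$ or $p-3,\dots,p+2$ a plateau. Each of these shares at least two syllables with $p+1,\dots,p+6$. The union would be a plateau of at least nine syllables, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:example}.]
Let $w$ be a geodesic word for $g\neq1$. Its first syllable is not straight, so some block has nonzero weight. By Lemma~\ref{L:blocks}, $\pi(g)\neq1$. Thus $\pi$ is injective on $H$.

Let $I=\sum_B|a(B)|$, and let $J$ be the sum of $|n_p|$ over the free syllables. Lemma~\ref{L:blocks} gives $I\leq|g|_{A_1}$. A hyperplane that is crossed only once separates the endpoints of the path, so $J\leq|g|_{A_1}$ as well.

If $p$ is not straight, then $|n_p|=|a(B)|$ for a block $B=\{p\}$. If $p$ is straight and free, then $|n_p|$ is a term of $J$. If $p$ is straight and not free, then Lemma~\ref{L:plateau} gives
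\[ |n_p|\leq|a(\{p,p+\varepsilon\})|+|n_{p+3\varepsilon}|, \]
where $p+3\varepsilon$ is free. These estimates use each block at most twice and each free syllable at most three times. Therefore
\[ |g|_H=\sum_p|n_p|\leq2I+3J\leq5\,|g|_{A_1}. \qedhere \]
\end{proof}

\end{document}
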